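# The Sample Exponent of Testing and Learning Monotone Distributions on the Hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of deciding, from independent samples, whether a distribution on $\{0,1\}^n$ is monotone or $\varepsilon$-far from every monotone distribution in total variation distance. The best known tester uses $O(2^n/(n\varepsilon^2))$ samples, and the best known lower bound is $2^{(1-\Theta(\sqrt\varepsilon)-o(1))n}$. We improve both bounds. For every sufficiently small constant $\varepsilon$, and more generally down to $\varepsilon=1/\sqrt{\log n}$, we show that the sample complexity is
$$2^{(1-\Theta(\varepsilon^2))n}.$$
We prove the same characterization for learning a monotone distribution, where the best previous upper bound was $2^{n-\Theta_\varepsilon(n^{1/5})}$. Both algorithms run in time polynomial in their sample size.

## 1 Introduction

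### 1.1 Background and Motivation

A distribution $p$ on $\{0,1\}^n$ is *monotone* if changing a coordinate from $0$ to $1$ never decreases the probability of a point. Monotonicity is a basic shape restriction for data with many binary features, and it assumes neither independence nor a parametric form.

Let $\mathcal M_n$ denote the class of monotone distributions. A *tester* receives i.i.d. samples from an arbitrary distribution $p$. With probability at least $2/3$, it must accept if $p\in\mathcal M_n$, and reject if $p$ is at total variation distance at least $\varepsilon$ from $\mathcal M_n$. A *learner* receives samples from some $p\in\mathcal M_n$ and must output, with probability at least $2/3$, a distribution within distance $\varepsilon$ of $p$.

Monotonicity testing of distributions was introduced by Batu, Kumar and Rubinfeld [BKR04]. On a line, or on a large grid of fixed dimension, its sample complexity scales as the square root of the domain size [ADK15]. The hypercube case has remained open since the work of Bhattacharyya, Fischer, Rubinfeld and Valiant [BFRV11]. All known testers and learners for it use $2^{n-o(n)}$ samples, while the known lower bounds leave room for an exponential saving at every fixed $\varepsilon$. We show that such a saving is possible, and we determine its exponent up to a constant factor.

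### 1.2 Our Results

In the following statements, $c,C,\varepsilon_0,n_0$ are positive absolute constants.

**Theorem 1 (Main Result).** *For all $n$ and $0<\varepsilon<1$, the class $\mathcal M_n$ can be tested with $m=O(2^{(1-c\varepsilon^2)n}/\varepsilon^2)$ samples in time $\mathrm{poly}(m)$. For $n\ge n_0$ and $0<\varepsilon\le\varepsilon_0$, every tester needs at least $2^{(1-C\varepsilon^2-C/\log n)n}$ samples.*

**Theorem 2 (Learning).** *For all $n$ and $0<\varepsilon<1$, the class $\mathcal M_n$ can be learned, with a monotone hypothesis, from $m=O(2^{(1-c\varepsilon^2)n}/\varepsilon^2)$ samples in time $\mathrm{poly}(m)$. For $n\ge n_0$ and $0<\varepsilon\le\varepsilon_0$, every learner needs $\Omega(2^{(1-C\varepsilon^2)n}/n)$ samples.*

For small constant $\varepsilon$, these results compare with earlier work as follows.

| Task | Previous lower bound | Previous upper bound | This work |
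|---|---|---|---|
| Testing | $2^{(1-\Theta(\sqrt\varepsilon)-o(1))n}$ [AGP+19] | $O(2^n/(n\varepsilon^2))$ [RV20] | $2^{(1-\Theta(\varepsilon^2))n}$ |
| Learning | $\Omega(2^{0.15n})$ [RS09, RV20] | $2^{n-\Theta_\varepsilon(n^{1/5})}$ [RV20] | $2^{(1-\Theta(\varepsilon^2))n}$ |

We have not optimized the constants. For testing, our two bounds do not match when $\varepsilon=o(1/\sqrt{\log n})$, and we leave that range open. Appendix C extends Theorem 1 to unate distributions and improves two estimation bounds of [RV20].

### 1.3 Overview of Techniques

Both halves of the proof build on the work of Canonne, Diakonikolas, Kane and Liu [CDKL22] on testing one-dimensional histograms.

**Sample Complexity Lower Bound.** Consider the uniform distribution on the points of weight at least $\ell=(1/2+\gamma)n$. Its lowest level has $2^{(1-O(\gamma^2))n}$ points and carries mass $\Omega(\gamma)$. We take $\gamma=\Theta(\varepsilon)$ and hide violations between levels $\ell$ and $\ell+1$.

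The usual way to hide a violation is to match many moments of a monotone ensemble and a non-monotone one. The obstacle is that a large violation on any given edge then becomes exponentially unlikely in the number $d$ of matched moments. We overcome this by giving each point exponentially many chances to lie on a violated edge.

We split the cube into blocks of dimension $k=2^{\Theta(d)}$ that impose no constraints on one another. Each block carries a random wave $\cos(\theta+\langle w,z\rangle)$. In the monotone case, all the frequencies $w_i$ are small. In the other case, each frequency equals $\pm\pi$ with probability $2^{-O(d)}$, so almost every block has a direction along which the wave changes sign. A single such direction violates a constant fraction of the block. Hence the distance from monotonicity does not decay with $d$. The two frequency distributions come from the polynomial-root construction of [CDKL22].

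**Sample-Efficient Tester.** Testing via learning [ADK15] needs a hypothesis whose error is small in a $\chi^2$ sense, because such an error can be checked with about $2^{n/2}$ samples. The idea we take from [CDKL22] is to reach a checkable hypothesis in rounds. Each round sieves out the parts where the hypothesis is unreliable and halves the unreliable mass.

On the cube we use a fractional version of this idea. The hypothesis $g$ comes with an *error bar* $s(x)$ at every point, and each round halves the expected value of
$$\sum_x\left(\frac{(p(x)-g(x))^2}{s(x)}+s(x)\right)$$
up to an additive $O(\varepsilon)$. Three observations make this possible.

1. The value $p(x)$ lies between the average of $p$ over any set of lower neighbors of $x$ and its average over any set of upper neighbors. If these sets have size $\Omega(n)$, the gaps sum to $O(\varepsilon)$ over the levels within $O(\varepsilon n)$ of the middle. The other levels are small enough to learn directly.
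2. All but an exponentially small fraction of the eigenvalues of the neighbor-averaging operator are close to zero. So with $2^{(1-\Omega(1))n}$ samples we can estimate the neighbor averages of $p-g$, with $\ell_2$ error a small constant times $\|p-g\|_2$, plus negligible noise.
3. Error bars can differ by exponential factors, so one unreliable neighbor could spoil an average. Each point therefore sieves out the neighbors whose error bars are much larger than the local mean. This discards at most a quarter of its neighbors, and the first observation still applies.

### 1.4 Prior and Related Work

The first sublinear tester on the cube used $2^n/\widetilde\Omega(n^{1/4})$ samples for constant $\varepsilon$ [BFRV11]. Rubinfeld and Vasilyan [RV20] gave the first sublinear learner, which estimates $p(x)$ from samples slightly below $x$. They combined it with a general distance estimator to obtain the tester in the table. The account in [CCR+25] quotes their learning bound as the record for testing; Theorem 1 is exponentially better than that bound too.

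The previous testing lower bound is due to Aliakbarpour, Gouleakis, Peebles, Rubinfeld and Yodpinyanee [AGP+19], who embed a fixed matching in the cube. We follow them in planting a moment-matched instance and padding the points above it. In our instance, the violated matching is random and hidden. Moment matching has a long history in distribution testing [Val11, WY19], and [CKZ23] applies it to monotonicity on grids whose side length is large compared with the dimension. We separate blocks by parity, a device also used to construct sparse induced subgraphs of the cube [CFGS88].

Sieving was proposed in [Can16], and the iterated form that we adapt is from [CDKL22]. Our final test is a reweighted version of the statistic of [ADK15]. Fourier truncation is a classical tool for learning Boolean functions [LMN93], including monotone ones [BT96]. Lemma 6 below is a truncated form of the standard identity between influence and bias, which was used for monotone distributions in [RS09].

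With subcube conditioning, which is a stronger form of access, monotonicity and unateness can be tested with polynomially many queries [CCR+25, LNQR26].

### 1.5 Preliminaries

Write $Q=\{0,1\}^n$ and $N=2^n$. Let $|x|$ be the Hamming weight of $x$, and let $L_\ell=\{x:|x|=\ell\}$. Norms are taken with respect to counting measure, so $\mathrm{TV}(p,q)=\frac12\|p-q\|_1$. We write $t_+=\max(t,0)$.

Let $\Gamma^+(x)$ and $\Gamma^-(x)$ be the sets of neighbors of $x$ of weight $|x|+1$ and $|x|-1$, and let $\Gamma(x)$ be their union. Define
$$A^\pm f(x)=\frac1n\sum_{y\in\Gamma^\pm(x)}f(y),\qquad A=A^++A^-.$$
The matrix $A$ is doubly stochastic. Hoeffding's inequality gives
$$\big|\{x:\ \big||x|-n/2\big|>tn\}\big|\le 2e^{-2t^2n}N. \tag{1}$$
For $a,b\ge0$ and $v>0$, the Cauchy–Schwarz inequality gives
$$\frac{(a+b)^2}{a+v}\le a+\frac{b^2}{v}. \tag{2}$$
If we draw $\mathrm{Poi}(m)$ samples from $p$, the counts of the points $x$ are independent $\mathrm{Poi}(mp(x))$ variables.

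## 2 Main Algorithmic Result: A Strongly Sublinear Monotonicity Tester

**A preliminary simplification.** Throughout this section, set
$$\beta=\varepsilon/2500,\qquad m^*=Ne^{-2\beta^2n}/\beta^2.$$
Our goal is to use $O(m^*)$ samples. If $\beta^2n<1$, then $m^*=\Omega(N/\varepsilon^2)$. In that case we can learn an arbitrary $p$ to accuracy $\varepsilon/4$ empirically, and solve both problems by finding the nearest monotone distribution with a linear program. We therefore assume $\beta^2n\ge1$.

Divide the cube into a *core* and a *tail*:
$$\mathcal C=\{x:\ \big||x|-n/2\big|\le\beta n\},\qquad \mathcal T=Q\setminus\mathcal C.$$

**Testing via Learning.** Our learner produces the following object.

**Definition 1 (Certificate).** A *certificate* is a pair of functions $g:Q\to\mathbb R$ and $s:Q\to[\beta/N,\infty)$. Its *cost* on $S\subseteq Q$ is
$$\Phi_S(g,s)=\sum_{x\in S}\left(\frac{(p(x)-g(x))^2}{s(x)}+s(x)\right).$$
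We write $\Phi$ for $\Phi_Q$.

By the AM–GM inequality, every certificate satisfies
$$\Phi(g,s)\ge2\|p-g\|_1. \tag{3}$$
The cost can be checked with few samples and with no assumption on $p$. We prove the next lemma in Appendix A.

**Lemma 3.** *Let $p$ be any distribution, let $q$ be a known distribution, and let $s\ge\beta(q+1/N)$ be known. There is a procedure* Verify *that draws $\mathrm{Poi}(1000\sqrt N/\beta^2)$ samples from $p$. With probability at least $0.96$, it accepts if $\Phi(q,s)\le\varepsilon$ and rejects if $\Phi(q,s)\ge4\varepsilon$.*

Most of this section is devoted to the following proposition.

**Proposition 4.** *There is an algorithm that draws $O(m^*)$ samples in expectation and always outputs some $q\in\mathcal M_n$ and $s\ge\beta(q+1/N)$. If $p\in\mathcal M_n$, then $\mathbf E\,\Phi(q,s)\le\varepsilon/10$.*

**Outline for Learning.** We first learn the tail, then improve a trivial certificate on the core for $2n$ rounds, and finally project onto $\mathcal M_n$. For the tail we use the add-one estimator (see [KOPS15]).

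**Lemma 5.** *Let $m_0=2m^*$, and let $X_x$ be the count of $x$ among $\mathrm{Poi}(m_0)$ samples. On $\mathcal T$, set $g(x)=(X_x+1)/m_0$ and $s(x)=\beta g(x)+\beta/N$. Then $\mathbf E\,\Phi_{\mathcal T}(g,s)\le4\beta$.*

*Proof.* For $X\sim\mathrm{Poi}(\lambda)$ we have $\mathbf E[\lambda/(X+1)]=1-e^{-\lambda}$. Hence
$$\mathbf E\,\frac{(\lambda-X-1)^2}{X+1}=1-\lambda e^{-\lambda}\le1,$$
which gives $\mathbf E[(p(x)-g(x))^2/g(x)]\le1/m_0$. By (1), $|\mathcal T|/m_0\le\beta^2$. Therefore
$$\mathbf E\,\Phi_{\mathcal T}(g,s)\le\frac{|\mathcal T|}{\beta m_0}+\beta\Big(1+\frac{|\mathcal T|}{m_0}\Big)+\beta\le4\beta.\qquad\blacksquare$$

### 2.1 Simultaneously Estimating Neighbor Averages

We first show that a monotone distribution varies little, in total, along the edges that meet the core. Define
$$\Delta(x)=\frac1n\sum_{y\in\Gamma(x)}|p(y)-p(x)|.$$

**Lemma 6.** *If $p\in\mathcal M_n$, then $\sum_{x\in\mathcal C}\Delta(x)\le10\beta$.*

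*Proof.* Let $P_\ell=p(L_\ell)$. By monotonicity,
$$\sigma_\ell:=\frac1n\sum_{x\in L_\ell}\sum_{y\in\Gamma^+(x)}|p(y)-p(x)|=\frac{(\ell+1)P_{\ell+1}-(n-\ell)P_\ell}{n}.$$
Let $b=\lfloor(1/2+\beta)n\rfloor$. One of the $\lceil1/\beta\rceil$ levels immediately above $b$, say level $t+1$, has mass at most $\beta$. Since $1/\beta\le\beta n$, we have $b\le t\le(1/2+2\beta)n$. Thus
$$\sum_{\ell=0}^t\sigma_\ell=\sum_{\ell=0}^t\frac{2\ell-n}{n}P_\ell+\frac{t+1}{n}P_{t+1}\le4\beta+\beta.$$
Every edge that meets $\mathcal C$ has its lower endpoint at level at most $t$, and is counted at most twice in $\sum_{x\in\mathcal C}\Delta(x)$. $\blacksquare$

Next we approximate $A^\pm$ by operators that suppress sampling noise. Fix
$$\tau=1/120,\qquad\rho=2e^{-\tau^2n/2}.$$

**Lemma 7.** *There are matrices $B^+,B^-$, computable in time $\mathrm{poly}(N)$, with the following property. Fix $S\subseteq Q$ and $g:Q\to\mathbb R$, and let $\hat p$ be the empirical distribution of $m$ samples from $p$. Then, for either sign,*
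$$\mathbf E\,\big\|B^\pm(\mathbf 1_S(\hat p-g))-A^\pm(\mathbf 1_S(p-g))\big\|_2^2\le\tau^2\|\mathbf 1_S(p-g)\|_2^2+\frac{\rho\,p(S)}m.$$

*Proof.* The functions $\chi_a(x)=N^{-1/2}(-1)^{\langle a,x\rangle}$, for $a\in Q$, form an orthonormal eigenbasis of $A$, with eigenvalues $\mu_a=1-2|a|/n$. Let
$$B=\sum_{a:\,|\mu_a|>\tau}\mu_a\chi_a\chi_a^{\top}.$$
Then $\|A-B\|_{\mathrm{op}}\le\tau$. By (1), the sum has at most $\rho N$ terms. Hence each column of $B$ has squared norm $\sum_{|\mu_a|>\tau}\mu_a^2/N\le\rho$.

Obtain $B^\pm$ from $B$ by keeping the entries $(x,y)$ with $|y|=|x|\pm1$ and setting the others to zero. Its columns also have squared norm at most $\rho$. Let $\Pi_\ell$ be the coordinate projection onto $L_\ell$, with $\Pi_{-1}=\Pi_{n+1}=0$. Then $A^\pm-B^\pm=\sum_\ell\Pi_\ell(A-B)\Pi_{\ell\pm1}$, so for every $f$,
$$\|(A^\pm-B^\pm)f\|_2^2=\sum_\ell\|\Pi_\ell(A-B)\Pi_{\ell\pm1}f\|_2^2\le\tau^2\|f\|_2^2. \tag{4}$$

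The error in the statement equals
$$(B^\pm-A^\pm)(\mathbf 1_S(p-g))+B^\pm(\mathbf 1_S(\hat p-p)).$$
The first term is deterministic and is bounded by (4). The second is the centered average of $m$ i.i.d. vectors. Each of these is a column of $B^\pm$ if the corresponding sample lies in $S$, and is zero otherwise. So the second term has mean zero and expected squared norm at most $\rho\,p(S)/m$. The cross term vanishes in expectation. $\blacksquare$

### 2.2 Sieving Unreliable Neighbors

We now describe one round of the learner.

> **Algorithm 1: Sieve-And-Refine**
>
> **Input:** a certificate $(g,s)$ and sample access to $p$.
>
> 1. Let $\hat p$ be the empirical distribution of $m_1=\lceil6400\rho N/\beta^2\rceil$ fresh samples.
> 2. Let $\bar s=As$. For $j\in\mathbb Z$, let $S_j=\{y:2^{j-1}<s(y)\le2^j\}$.
> 3. For $x\in\mathcal C$, let $J(x)=\lceil\log_2(4\bar s(x))\rceil$, and keep the neighbors
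> $$G^\pm(x)=\{y\in\Gamma^\pm(x):s(y)\le2^{J(x)}\}.$$
> 4. For $x\in\mathcal C$, compute
> $$g^\pm(x)=\frac1{|G^\pm(x)|}\Big(\sum_{y\in G^\pm(x)}g(y)+n\sum_{j\le J(x)}B^\pm(\mathbf 1_{S_j}(\hat p-g))(x)\Big).$$
> 5. Output $(g',s')$, which equals $(g,s)$ on $\mathcal T$ and is given on $\mathcal C$ by
> $$g'=\frac{g^++g^-}2,\qquad s'=\frac{|g^+-g^-|}2+\frac{\bar s}4+\frac\beta N.$$

By Markov's inequality, at most $n/4$ neighbors $y$ of $x$ have $s(y)>4\bar s(x)$. A core point has at least $(1/2-\beta)n$ neighbors on each side. Hence
$$|G^\pm(x)|\ge n/5\qquad\text{for all }x\in\mathcal C. \tag{5}$$
In particular, the algorithm is well defined and outputs a certificate for every $p$.

**Lemma 8 (Sieving Lemma).** *If $p\in\mathcal M_n$, then for every input certificate $(g,s)$,*
$$\mathbf E\,\Phi_{\mathcal C}(g',s')\le\tfrac12\Phi(g,s)+52\beta.$$

*Proof.* Write $r=p-g$ and $R=\sum_{x\in Q}r(x)^2/s(x)$, so that $\Phi(g,s)=R+\|s\|_1$. For $x\in\mathcal C$, let $F^\pm(x)$ be the average of $p$ over $G^\pm(x)$. Monotonicity and (5) give
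$$F^-(x)\le p(x)\le F^+(x),\qquad F^+(x)-F^-(x)\le5\Delta(x). \tag{6}$$

*Accuracy of the averages.* Define
$$\xi_j^\pm=B^\pm(\mathbf 1_{S_j}(\hat p-g))-A^\pm(\mathbf 1_{S_j}r).$$
Since $\sum_{y\in G^\pm(x)}r(y)=n\sum_{j\le J(x)}A^\pm(\mathbf 1_{S_j}r)(x)$, we have
$$g^\pm(x)-F^\pm(x)=\frac n{|G^\pm(x)|}\sum_{j\le J(x)}\xi_j^\pm(x).$$
Also, $\sum_{j\le J(x)}2^j=2^{J(x)+1}\le16\bar s(x)$. By (5) and Cauchy–Schwarz,
$$(g^\pm(x)-F^\pm(x))^2\le400\,\bar s(x)\sum_j2^{-j}\xi_j^\pm(x)^2.$$
Every $y\in S_j$ satisfies $2^j\ge s(y)\ge\beta/N$. Lemma 7 therefore gives
$$\sum_j2^{-j}\,\mathbf E\|\xi_j^\pm\|_2^2\le\tau^2R+\frac{\rho N}{\beta m_1}\le\tau^2R+\frac\beta{6400}.$$
Let $\xi(x)=\max_\pm|g^\pm(x)-F^\pm(x)|$. Adding the bounds for the two signs, we obtain
$$\mathbf E\sum_{x\in\mathcal C}\frac{\xi(x)^2}{\bar s(x)}\le800\Big(\tau^2R+\frac\beta{6400}\Big)\le\frac R{16}+\frac\beta8. \tag{7}$$

*Cost of the new certificate.* Fix $x\in\mathcal C$ and omit it from the notation. Put $h=|g^+-g^-|/2$. By (6), $g^--\xi\le p\le g^++\xi$, so $|p-g'|\le h+\xi$. Inequality (2) yields
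$$\frac{(p-g')^2}{s'}\le\frac{(h+\xi)^2}{h+\bar s/4}\le h+\frac{4\xi^2}{\bar s}.$$
By (6) and AM–GM,
$$2h\le5\Delta+2\xi\le5\Delta+\frac{4\xi^2}{\bar s}+\frac{\bar s}4.$$
Combining these two bounds with the definition of $s'$ gives
$$\frac{(p-g')^2}{s'}+s'\le5\Delta+\frac{8\xi^2}{\bar s}+\frac{\bar s}2+\frac\beta N.$$
Now sum over $\mathcal C$ and take expectations. By Lemma 6, inequality (7) and the identity $\|\bar s\|_1=\|s\|_1$,
$$\mathbf E\,\Phi_{\mathcal C}(g',s')\le50\beta+\Big(\frac R2+\beta\Big)+\frac{\|s\|_1}2+\beta=\frac12\Phi(g,s)+52\beta.\qquad\blacksquare$$

### 2.3 Main Testing Algorithm

> **Algorithm 2: Test-Monotonicity**
>
> 1. Define $(g_0,s_0)$ on $\mathcal T$ as in Lemma 5. On $\mathcal C$, set $g_0=0$ and $s_0=1$.
> 2. For $t=1,\dots,2n$, let $(g_t,s_t)$ be the output of Sieve-And-Refine on $(g_{t-1},s_{t-1})$.
> 3. By linear programming, find $q\in\mathcal M_n$ minimizing $\|q-g_{2n}\|_1$. Set $s=s_{2n}+|q-g_{2n}|+\beta q$.
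> 4. Run Verify on $(q,s)$ with fresh samples, and return its answer.

*Proof of Proposition 4.* We use Steps 1–3. By construction, $q\in\mathcal M_n$ and $s\ge\beta(q+1/N)$. The expected number of samples is
$$m_0+2nm_1=2m^*+O\big(n+ne^{-n/28800}N/\beta^2\big).$$
This is $O(m^*)$, because $2\beta^2<1/57600$.

Suppose that $p\in\mathcal M_n$, and let $\phi_t=\mathbf E\,\Phi(g_t,s_t)$. By Lemma 5, $\phi_0\le N+1+4\beta\le N+2$. The certificate never changes on the tail, and each round uses fresh samples. So Lemmas 5 and 8 give $\phi_{t+1}\le\phi_t/2+56\beta$. Since $\beta\ge n^{-1/2}$, it follows that
$$\phi_{2n}\le\frac{N+2}{N^2}+112\beta\le113\beta.$$

It remains to account for the projection. By (2), at every point,
$$\frac{(p-q)^2}{s}\le|q-g_{2n}|+\frac{(p-g_{2n})^2}{s_{2n}}.$$
Since $p$ is feasible in Step 3, we have $\|q-g_{2n}\|_1\le\|p-g_{2n}\|_1$. Together with (3), this gives
$$\Phi(q,s)\le\Phi(g_{2n},s_{2n})+2\|q-g_{2n}\|_1+\beta\le2\Phi(g_{2n},s_{2n})+\beta.$$
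Hence $\mathbf E\,\Phi(q,s)\le227\beta<\varepsilon/10$. $\blacksquare$

*Proof of the upper bounds in Theorems 1 and 2.*

**Completeness.** Let $p\in\mathcal M_n$. By Proposition 4 and Markov's inequality, $\Phi(q,s)\le\varepsilon$ with probability at least $0.9$. By Lemma 3, Algorithm 2 then accepts with overall probability at least $0.86$. Moreover, $\Phi(q,s)\le\varepsilon$ implies $\mathrm{TV}(p,q)\le\varepsilon/4$ by (3). So Steps 1–3 form the required learner.

**Soundness.** Let $p$ be $\varepsilon$-far from $\mathcal M_n$. The hypothesis $q$ is always monotone, so (3) gives $\Phi(q,s)\ge4\varepsilon$. By Lemma 3, the algorithm rejects with probability at least $0.96$.

**Sample complexity.** The expected total number of samples is $O(m^*+\sqrt N/\beta^2)=O(m^*)$. Aborting when the total exceeds $100$ times its expectation gives a worst-case bound and adds at most $0.01$ to the error probability. Finally, $m^*=O(2^{(1-c\varepsilon^2)n}/\varepsilon^2)$ for $c=2/(2500^2\ln2)$.

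**Running time.** Each round has at most $N$ nonempty sets $S_j$, and so needs at most $2N+1$ matrix–vector products. The linear program has $O(nN)$ constraints. The total time is $\mathrm{poly}(N,1/\varepsilon)$, which is polynomial in $m^*$. $\blacksquare$

## 3 Sample Complexity Lower Bound

In this section $0<\varepsilon\le\varepsilon_0:=1/2000$, and $n$ is larger than a suitable absolute constant. Set
$$\gamma=200\varepsilon\le\frac1{10},\qquad\ell=\lceil(1/2+\gamma)n\rceil,\qquad H=\sum_{j\ge\ell}\binom nj.$$
We need two estimates:
$$\binom n\ell\ge2\gamma H,\qquad\binom n\ell\ge\binom n{\ell+1}\ge\frac{2^{(1-4\gamma^2)n}}{4(n+1)}. \tag{8}$$
The first holds because $\binom n{j+1}/\binom nj\le1-2\gamma$ for all $j\ge\ell$. The second follows from $\binom nj\ge2^{nh_2(j/n)}/(n+1)$ and the binary entropy bound $h_2(1/2+t)\ge1-4t^2$, with $t\le\gamma+2/n$.

The frequencies of our waves are supplied by the following lemma, which is proved in Appendix B.

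**Lemma 9.** *For every integer $d\ge1$, there are real random variables $W,W'$ such that:*

1. *$|W|\le\pi/3$ always;*
2. *$\Pr[|W'|=\pi]\ge6\cdot14^{-d}$;*
3. *$\mathbf E\,e^{\mathrm ijW}=\mathbf E\,e^{\mathrm ijW'}$ for every integer $j$ with $|j|<d$.*

**The hard instances.** Let $d=\lfloor\frac12\log_{14}n\rfloor$ and $k=14^d\le\sqrt n$. Write points as $x=(u,z)$, with $u\in\{0,1\}^{n-k}$ and $z\in\{0,1\}^k$. The *block* of $u$ is $\{u\}\times\{0,1\}^k$.

In each of its $k$ directions, this block has exactly $c_u=\binom{k-1}{\ell-|u|}$ edges between $L_\ell$ and $L_{\ell+1}$, where out-of-range binomial coefficients are zero. We have
$$\sum_uc_u=\binom{n-1}\ell\ge\frac13\binom n\ell.$$
Choose a parity of $|u|$ that contributes at least half of this sum, and call $u$ *active* if it has that parity. By (8),
$$M:=\sum_{u\text{ active}}c_u\ge\frac16\binom n\ell\ge\frac{\gamma H}3. \tag{9}$$

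For every active $u$, draw a uniform phase $\theta_u\in[0,2\pi)$ and a vector $w_u\in\mathbb R^k$, all independently. The coordinates of $w_u$ are i.i.d. copies of $W$ in the ensemble $D_{\mathrm{YES}}$, and i.i.d. copies of $W'$ in the ensemble $D_{\mathrm{NO}}$. For $x=(u,z)$ with $u$ active, let $\varphi(x)=\theta_u+\langle w_u,z\rangle$. Define $f:Q\to[0,3]$ by the following table, and let $p_f=f/\|f\|_1$.

| Level of $x=(u,z)$ | $u$ active | $u$ inactive |
|---|---|---|
| above $\ell+1$ | $3$ | $3$ |
| $\ell+1$ | $2+\cos\varphi(x)$ | $3$ |
| $\ell$ | $1+\cos\varphi(x)$ | $0$ |
| below $\ell$ | $0$ | $0$ |

In both ensembles,
$$\binom n{\ell+1}\le\|f\|_1\le3H. \tag{10}$$

**Proposition 10.** *Let $\lambda=2^{-k-n/d}/300$.*

1. *Under $D_{\mathrm{YES}}$, the distribution $p_f$ is always monotone.*
2. *Under $D_{\mathrm{NO}}$, it is $\varepsilon$-far from $\mathcal M_n$ with probability at least $0.99$.*
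3. *Draw $f$, and then draw independent counts $X_x\sim\mathrm{Poi}(\lambda f(x))$. The laws of $(X_x)_{x\in Q}$ under the two ensembles are within total variation distance $0.01$.*

*Proof.* **Part 1.** Only edges from $x\in L_\ell$ to $y\in L_{\ell+1}$ need to be checked. If either endpoint lies in an inactive block, then $f(x)=0$ or $f(y)=3$, so $f(x)\le f(y)$. Otherwise both endpoints lie in the same active block, because changing one coordinate of $u$ changes its parity. If the edge has direction $i\in[k]$ in that block, then
$$f(y)-f(x)=1+\cos(\varphi(x)+w_{u,i})-\cos\varphi(x)\ge1-2|\sin(w_{u,i}/2)|\ge0.$$

**Part 2.** Call an active $u$ *flipped* if $|w_{u,i}|=\pi$ for some $i$, and let $i(u)$ be the first such index. By Lemma 9, each active $u$ is flipped with probability at least $1-e^{-6}>0.99$.

In every flipped block, take the $c_u$ edges $(x,y)\in L_\ell\times L_{\ell+1}$ in direction $i(u)$. Together these edges form a matching $E$. Each of them satisfies $\cos\varphi(y)=-\cos\varphi(x)$, and therefore
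$$f(x)-f(y)=2\cos\varphi(x)-1. \tag{11}$$
Let $Y=\sum_{(x,y)\in E}(f(x)-f(y))_+$. Conditioned on $w_u$, the angle $\varphi(x)$ is uniform modulo $2\pi$, and
$$\frac1{2\pi}\int_0^{2\pi}(2\cos t-1)_+\,dt=\frac{\sqrt3}\pi-\frac13>0.21.$$
Hence $\mathbf E\,Y\ge M/5$. The contributions of different blocks to $Y$ are independent, and that of block $u$ lies in $[0,c_u]$. So $\mathrm{Var}\,Y\le\sum_{u\text{ active}}c_u^2\le2^kM$. Chebyshev's inequality gives
$$\Pr[Y<M/10]\le100\cdot2^k/M\le0.01,$$
where the last step uses $k\le\sqrt n$, (8) and (9).

For every monotone $q$ and every $(x,y)\in E$,
$$|p_f(x)-q(x)|+|p_f(y)-q(y)|\ge(p_f(x)-p_f(y))_+.$$
The edges of $E$ are disjoint. So whenever $Y\ge M/10$, inequalities (9) and (10) give
$$\mathrm{TV}(p_f,q)\ge\frac{Y}{2\|f\|_1}\ge\frac M{60H}\ge\frac\gamma{180}>\varepsilon.$$

**Part 3.** Generate the counts by thinning. First place $\mathrm{Poi}(3\lambda)$ *proposals* at each point, independently of one another and of $f$. Then keep each proposal at $x$ independently with probability $f(x)/3$.

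The number of proposals in a block is Poisson with mean $\mu=3\lambda2^k=2^{-n/d}/100$. It is at least $d$ with probability at most $\mu^d\le2^{-n}/100$. So with probability at least $0.99$, every block receives fewer than $d$ proposals.

Fix any such placement of proposals. The outcomes in different blocks are independent, and in an inactive block their law does not depend on the ensemble. In an active block, the probability of a given pattern of kept proposals is the expectation of a product of fewer than $d$ factors. Each factor has the form
$$a+b\cos(\theta_u+\langle w_u,z\rangle),$$
with $a,b\in\mathbb R$ and $z\in\{0,1\}^k$ fixed. This product is a linear combination of terms
$$e^{\mathrm ij_0\theta_u}\prod_{t=1}^ke^{\mathrm ij_tw_{u,t}},\qquad j_t\in\mathbb Z,\quad|j_t|<d.$$
By independence and Lemma 9, each term has the same expectation in both ensembles. So the conditional laws of the counts are identical, which proves the claim. $\blacksquare$

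*Proof of the lower bound in Theorem 1.* Suppose that a tester uses $m\le\frac\lambda2\binom n{\ell+1}$ samples. Given the counts of Proposition 10, list the counted points in random order. Conditioned on $f$, this list consists of $\mathrm{Poi}(\lambda\|f\|_1)$ i.i.d. samples from $p_f$.

By (10), the expected length of the list is at least $\lambda\binom n{\ell+1}\ge2m$. By (8), this quantity tends to infinity with $n$. So the list has at least $m$ entries with probability at least $0.99$. Run the tester on the first $m$ entries, and reject if there are too few.

This procedure accepts with probability at least $2/3-0.01$ under $D_{\mathrm{YES}}$, and at most $1/3+0.01$ under $D_{\mathrm{NO}}$. That contradicts Part 3 of Proposition 10. Hence
$$m>\frac\lambda2\binom n{\ell+1}\ge2^{\,n-4\gamma^2n-n/d-k-O(\log n)}\ge2^{(1-C\varepsilon^2-C/\log n)n}.\qquad\blacksquare$$

For learning, one random level is enough.

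*Proof of the lower bound in Theorem 2.* Form $K=\lfloor\frac12\binom n\ell\rfloor\ge\frac13\binom n\ell$ disjoint pairs of points in $L_\ell$. Select one point of each pair, uniformly and independently. Let $p$ be uniform on the selected points together with all points above level $\ell$. Then $p$ is monotone. Its support size $Z$ does not depend on the selection, and $\binom n{\ell+1}\le Z\le H$.

Suppose that a learner draws at most $Z/100$ samples. Each pair is hit with probability at most $1/100$. By Markov's inequality, with probability at least $0.98$, at least $K/2$ pairs are not hit.

Condition on such a sample and on the learner's output. The selections in the pairs that were not hit are still independent and uniform. In each such pair, the two possible restrictions of $p$ are at $\ell_1$ distance $2/Z$. So the output has $\ell_1$ error at least $1/Z$ on that pair with probability at least $1/2$.

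By a Chernoff bound, with probability at least $0.99$ this happens for at least $K/5$ pairs. The total variation error is then at least $K/(10Z)\ge\gamma/15>\varepsilon$, by (8). Thus every learner needs more than $Z/100=\Omega(2^{(1-4\gamma^2)n}/n)$ samples. $\blacksquare$

# APPENDIX

## A Deferred Proof from Section 2

*Proof of Lemma 3.* Let $m=1000\sqrt N/\beta^2$, and let $X_x\sim\mathrm{Poi}(mp(x))$ be the sample counts. Verify computes
$$Z=\sum_x\left(\frac{(X_x-mq(x))^2-X_x}{m^2s(x)}+s(x)\right)$$
and accepts if and only if $Z\le2\varepsilon$.

For $X\sim\mathrm{Poi}(\lambda)$ and any real $\mu$, write
$$(X-\mu)^2-X=\big[(X-\lambda)^2-X\big]+2(\lambda-\mu)(X-\lambda)+(\lambda-\mu)^2.$$
The first two terms have mean zero and are uncorrelated. Their variances are $2\lambda^2$ and $4\lambda(\lambda-\mu)^2$.

Put $\Phi=\Phi(q,s)$ and $V=\sum_xp(x)^2/s(x)^2$. Then $\mathbf E\,Z=\Phi$. Since $p(x)/s(x)\le\sqrt V$ for every $x$,
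$$\mathrm{Var}\,Z=\frac{2V}{m^2}+\frac4m\sum_x\frac{p(x)}{s(x)}\cdot\frac{(p(x)-q(x))^2}{s(x)}\le\frac{2V}{m^2}+\frac{4\sqrt V\,\Phi}m.$$
Let $\Psi=\max(\Phi,\varepsilon)\ge\beta$. Using $p^2\le2q^2+2(p-q)^2$, together with $s\ge\beta q$ and $s\ge\beta/N$, we get
$$V\le\frac{2N}{\beta^2}+\frac{2N\Phi}\beta\le\frac{4N\Psi^2}{\beta^4}.$$
Thus $\sqrt V/m\le\Psi/500$, and so $\mathrm{Var}\,Z\le\Psi^2/100$.

By Chebyshev's inequality, $|Z-\Phi|<\Psi/2$ with probability at least $0.96$. On this event, $\Phi\le\varepsilon$ implies $Z<3\varepsilon/2$, and $\Phi\ge4\varepsilon$ implies $Z>2\varepsilon$. $\blacksquare$

## B Lower Bound: Construction of Moment-Matching Angles

As in [CDKL22, Appendix B], we add a prescribed root to a rescaled Chebyshev polynomial, and weight every root by the reciprocal of the derivative there.

*Proof of Lemma 9.* Let $T_d$ be the Chebyshev polynomial defined by $T_d(\cos\vartheta)=\cos d\vartheta$, and set
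$$P(t)=(t+1)\,T_d(4t-3).$$
This polynomial has $d+1$ simple roots: the point $-1$, and $d$ points of $(1/2,1)$. For $0\le j<d$, Lagrange interpolation at the roots $r$ gives
$$t^j=\sum_r\frac{r^jP(t)}{(t-r)P'(r)}.$$
Comparing the coefficients of $t^d$, we obtain
$$\sum_r\frac{r^j}{P'(r)}=0\qquad(0\le j<d). \tag{12}$$

Let $\mathcal R'$ be the set of roots at which $P'$ has the same sign as $P'(-1)$, and let $\mathcal R\subset(1/2,1)$ be the set of the other roots. By (12) with $j=0$,
$$\kappa:=\sum_{r\in\mathcal R}\frac1{|P'(r)|}=\sum_{r\in\mathcal R'}\frac1{|P'(r)|}.$$
Let $U$ and $U'$ be supported on $\mathcal R$ and $\mathcal R'$ respectively, each taking the value $r$ with probability $1/(\kappa|P'(r)|)$. By (12), their moments of order less than $d$ agree.

At a root $r\ne-1$, write $4r-3=\cos\vartheta$. Then $|T_d'(\cos\vartheta)|=d/|\sin\vartheta|\ge d$, so $|P'(r)|\ge4(1+r)d\ge6d$. Hence $\kappa\le1/6$. At the remaining root,
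$$|P'(-1)|=T_d(7)=\tfrac12\big((7+\sqrt{48})^d+(7-\sqrt{48})^d\big)\le14^d.$$
Therefore $\Pr[U'=-1]\ge6\cdot14^{-d}$.

Finally, let $\sigma$ be an independent uniform sign, and put $W=\sigma\arccos U$ and $W'=\sigma\arccos U'$. The first two properties follow from $U>1/2$ and the bound just proved. For $|j|<d$, symmetry and moment matching give
$$\mathbf E\,e^{\mathrm ijW}=\mathbf E\,T_{|j|}(U)=\mathbf E\,T_{|j|}(U')=\mathbf E\,e^{\mathrm ijW'}.\qquad\blacksquare$$

## C Applications to Unateness Testing and Estimation

A distribution is *unate* if it becomes monotone after some set of coordinates is complemented [LNQR26].

**Theorem 11.** *Unateness can be tested with $O(n2^{(1-c\varepsilon^2)n}/\varepsilon^2)$ samples, and the lower bound of Theorem 1 also holds for testing unateness. In particular, for large $n$ and $1/\sqrt{\log n}\le\varepsilon\le\varepsilon_0$, its sample complexity is $2^{(1-\Theta(\varepsilon^2))n}$.*

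*Proof.* For the upper bound we use the generic reduction noted in [LNQR26]. Reduce the error probability of our monotonicity tester to $2^{-n}/3$ by taking the majority of $O(n)$ runs. Apply it to all $2^n$ complementations of the same sample, and accept if any of them is accepted. A union bound proves correctness.

For the lower bound we use the ensembles of Section 3. Monotone distributions are unate, so it suffices to extend Part 2 of Proposition 10. For $a\in\{\pm1\}^k$, let
$$Y_a=\sum_{(x,y)\in E}\big(a_{i(u)}(f(x)-f(y))\big)_+,$$
where $u$ is the block containing the edge.

By (11), each summand lies in $[0,3]$. Its mean, conditioned on $w_u$, exceeds $0.21$ if $a_{i(u)}=1$ and is at least $1$ if $a_{i(u)}=-1$. Hence $\mathbf E\,Y_a\ge M/5$ and $\mathrm{Var}\,Y_a\le9\cdot2^kM$. By Chebyshev's inequality and a union bound, all the $Y_a$ are at least $M/10$, except with probability at most $900\cdot4^k/M\le0.01$.

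Now let $q$ be unate, and let $a$ record its orientations in the last $k$ coordinates, with $+1$ for nondecreasing and $-1$ for nonincreasing. Summing over the matching as before gives $\mathrm{TV}(p_f,q)\ge Y_a/(2\|f\|_1)>\varepsilon$. $\blacksquare$

Rubinfeld and Vasilyan [RV20] solve the next two tasks with $2^{n-\Theta_\varepsilon(\sqrt n)}$ samples.

**Corollary 12.** *Let $p\in\mathcal M_n$, and let $\mathbf u$ be the uniform distribution on $Q$. With $O(2^{(1-c\varepsilon^2)n}/\varepsilon^2)$ samples and success probability at least $2/3$, one can estimate $\mathrm{TV}(p,\mathbf u)$ to within $\varepsilon$. If every nonzero probability of $p$ is at least $2^{-n}$, one can also estimate the support size of $p$ to within $\varepsilon2^n$.*

*Proof.* Learn $q$ by Theorem 2 and output $\mathrm{TV}(q,\mathbf u)$. The first claim follows from the triangle inequality. Under the additional promise,
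$$\frac{|\mathrm{supp}(p)|}{N}=\sum_x\min\Big(p(x),\frac1N\Big)=1-\mathrm{TV}(p,\mathbf u),$$
which gives the second. $\blacksquare$
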